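\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\kk{\Bbbk}
\newcommand\U{\mathbf U}
\newcommand\Ui{\mathbf U^\imath}
\newcommand\A{\mathbf A}
\newcommand\EK{{}^\tau\mathbf B}
\newcommand\g{\mathfrak g}
\newcommand\fk{\mathfrak k}
\newcommand\fl{\mathfrak l}
\newcommand\fn{\mathfrak n}
\newcommand\ft{\mathfrak t}
\newcommand\fI{\mathfrak I}
\newcommand\fJ{\mathfrak J}
\newcommand\fM{\mathfrak M}
\newcommand\fp{\mathfrak p}
\newcommand\cK{\mathcal K}
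\newcommand\cC{\mathcal C}
\newcommand\cR{\mathcal R}
\newcommand\KK{\mathbb K}
\newcommand\LL{\mathbb L}
\newcommand\sk{\mathsf k}
\newcommand\act{\triangleright}
\newcommand\hL{\widehat\Lambda}
\newcommand\hot{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}

\title[Finite-dimensional modules over iquantum groups]{On finite-dimensional modules over iquantum groups and orientifold KLRW algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite-dimensional simple modules over the iquantum group of an arbitrary Satake diagram of finite type, for transcendental $q$, up to a gauge equivalence whose classes are finite. The parameters are primitive ideals of enveloping algebras lying over certain spherical twisted conjugacy classes. Each gauge class is determined by a highest weight module over an extension of the Enomoto--Kashiwara algebra, and the restrictions of quantum group modules embed fully faithfully into Enomoto--Kashiwara modules. We also prove that orientifold KLRW algebras categorify tensor products over the Enomoto--Kashiwara algebra, answering a question of Shen, Song and Xiong.
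\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Enomoto and Kashiwara \cite{EK06} attached to a Dynkin diagram with an involution $\tau$ an algebra $\EK$ and simple highest weight modules ${}^\tau V(\mu)$. When $\tau$ fixes no vertex, Varagnolo and Vasserot \cite{VV11} categorified these modules by orientifold KLR algebras. Diagrams with involution also define iquantum groups $\Ui$, the coideal subalgebras of quantum groups that quantize symmetric subalgebras $\fk\subset\g$ \cite{Le99,Ko14}. Shen--Su--Xiong \cite{SSuX25} raised the question of how $\EK$ and $\Ui$ are related. Shen--Song--Xiong \cite{SSX26} then introduced orientifold KLRW (oKLRW) algebras in order to describe weight modules over truncated shifted iYangians. They asked whether these algebras categorify tensor products for a quantum symmetric pair.

One difficulty is that $\EK$ has a highest weight theory, whereas the definition of $\Ui$ suggests none. In fact, to our knowledge, the finite-dimensional simple $\Ui$-modules have been classified only for particular Satake diagrams. Iorgov--Klimyk \cite{IK05} treated type AI. Besides the deformations of $\fk$-modules, their list contains nonclassical modules, which have no limit at $q=1$. Molev \cite{Mo06} treated type AII. Watanabe \cite{Wa20,Wa21} developed highest weight theories for classes of modules in types AI, AII and AIII, and Letzter \cite{Le19} constructed Cartan subalgebras of $\Ui$. For recent work using webs, see \cite{BER26,LWa26}.

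The main goal of this paper is a classification valid for all Satake diagrams of finite type, with no restriction on the weights or on the behavior at $q=1$. The same method relates $\Ui$ to $\EK$ and identifies what the oKLRW algebras categorify.

Our intermediate object is the twisted reflection equation algebra $\A$. It maps to $\Ui$ by the universal K-matrix of Balagovi\'c--Kolb \cite{BK19,Ko20}, which builds on \cite{KS09,BW18}. De Commer--Matassa \cite{DM20} related $\A$ both to completions of $\Ui$ and to a twisted Heisenberg double, which is essentially $\EK$. We regard $\Ui$ as a transversal slice in $\A$, in the spirit of Sevostyanov's $q$-W-algebras \cite{Se11}. The comparison of ideals through completions follows Losev's work on finite W-algebras \cite{Lo10,Lo11}. For $\tau=1$, the ideals of $\A$ were studied by Joseph and Letzter; see \cite{Jo95}. The relation between spherical conjugacy classes and Bruhat cells comes from \cite{CCC05,Lu11}.

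\subsection{Main results}\label{sec:main}
We work over the field of Puiseux series $\kk=\bigcup_n\C(\!(h^{1/n})\!)$, with $q=e^h$. The pair $(\kk,q)$ is abstractly isomorphic to $\C$ with any transcendental number, so the results apply in that setting too.

Let $\g$ be a semisimple Lie algebra with simply connected group $G$, maximal torus $T$ and weight lattice $P$. Fix the Satake diagram $(I=I_\circ\sqcup I_\bullet,\sigma)$ of a symmetric pair $(\g,\fk)$, and let $\Ui$ be its iquantum group. Let $w_0$ and $w_\bullet$ be the longest elements for $I$ and $I_\bullet$, and put
\[
\Theta=-w_\bullet\sigma,\qquad \tau=-w_0\sigma .
\]
The diagram involution $\tau$ acts on $G$ by a pinned automorphism, and $G$ acts by conjugation on the coset $G\tau\subset G\rtimes\langle\tau\rangle$. Let $\mathsf P$ be the standard parabolic subgroup defined by $I_\bullet$. We call a conjugacy class $C\subset G\tau$ \emph{admissible} if
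\[
\dim C=\dim\g/\fk\qquad\text{and}\qquad C\cap\mathsf Pw_0\mathsf P\tau\neq\varnothing .
\]
Admissible classes are spherical; see Lemma \ref{lem:criterion}.

Every element of $\kk^\times$ is uniquely a monomial $ch^r$, with $c\in\C^\times$ and $r\in\Q$, times the exponential of a series of positive valuation. Every semisimple class in $G\tau$ meets $T^\tau\tau$. It therefore has a well-defined \emph{monomial part}, which is the class of an element of $T^\tau\tau$ with monomial coordinates. Fix a set $\mathcal S$ of representatives of the monomial classes. For $s\in\mathcal S$, the centralizer $\g^s$ is reductive, with Cartan subalgebra $\ft^\tau$. A central character of $U(\g^s)$ with parameter $\xi\in(\ft^\tau)^*$ is \emph{moderate} if $h\xi$ has positive valuation. For example, all complex parameters are moderate.

The associated variety of a primitive ideal $J\subset U(\g^s)$ is the closure of the orbit of a nilpotent element $e$ \cite{Jo85}. Let $C(s,J)\subset G\tau$ be the class of $s\exp(e)$.

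Two $\Ui$-modules are \emph{gauge equivalent} if their K-matrices are conjugate by an element of $T$; see Definition \ref{def:gauge}. Gauge classes of simple modules are finite. In split type they are the orbits of the sign changes $B_i\mapsto\alpha_i(t)B_i$, where $t\in T$ and $t^2=1$.

\begin{theorem}[Theorem \ref{thm:classification}]
The gauge classes of finite-dimensional simple $\Ui$-modules are in bijection with the pairs $(s,J)$ such that $s\in\mathcal S$, $J$ is a primitive ideal of $U(\g^s)$ with moderate central character, and $C(s,J)$ is admissible.
\end{theorem}

Primitive ideals and their associated varieties are described by Kazhdan--Lusztig cells and the Springer correspondence, so this parameter set is known. For instance, in split type $E_8$ there are exactly two families. One is indexed by the finite-dimensional simple $\mathfrak{so}_{16}$-modules, and the other by the primitive ideals over the nilpotent orbit $4A_1$.

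The proof has two steps. In Theorem \ref{thm:slice} we compare $\Ui$-modules with ideals of $\A$. In Theorem \ref{thm:ideals} we compare ideals of $\A$ with ideals of the algebras $U(\g^s)$. The second step also attaches highest weights to every finite-dimensional simple module; see Theorem \ref{thm:highest}.

Let $\cC$ be the category of finite-dimensional type $1$ modules over $\U=U_q(\g)$. We show that $\EK$ is a $\U$-comodule algebra, so that its modules can be tensored with objects of $\cC$.

\begin{theorem}[Theorems \ref{thm:functor} and \ref{thm:categorification}]\leavevmode
\begin{enumerate}
\item For every Satake diagram of finite type there is a simple highest weight $\EK$-module $\LL_0$ such that $V\mapsto\LL_0\otimes V$ is a fully faithful functor from the restrictions to $\Ui$ of objects of $\cC$ to $\EK$-modules.
\item For a quiver with involution as in \cite{SSX26}, the oKLRW algebra with framing $\mu$ and red strands $\lambda^{(1)},\dots,\lambda^{(\ell)}$ categorifies the $\EK$-module
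\[
{}^\tau V(\mu)\otimes V(\lambda^{(1)})\otimes\cdots\otimes V(\lambda^{(\ell)}).
\]
\end{enumerate}
\end{theorem}

Part (1) is an algebraic counterpart of one of the equivalences conjectured in the operator algebraic setting in \cite{DNTY19}. Note that $\EK$ is defined by $\tau$, while $\Ui$ is defined by $\sigma$. In particular, the oKLRW algebras that govern iYangians of type $\mathrm{AIII}_{2n}$ categorify tensor products over the iquantum group of type $\mathrm{AI}_{2n}$; see Corollary \ref{cor:AI}.

\subsection{Further directions}
First, we do not determine the size of a gauge class or the dimension of its members. In split type, Proposition \ref{prop:dimension} gives one relation between them. We expect the dimension to be that of the finite W-algebra modules attached to $J$ in \cite{Lo11}.

Second, part (1) above allows $\tau$-fixed vertices, while part (2) does not. It therefore predicts the Grothendieck groups of oKLRW algebras with fixed vertices.

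Third, part (2) holds beyond finite type, where we do not know which symmetric pair should replace $(\g,\fk)$.

\section{Twisted reflection equation algebras}
In this section we recall the algebra $\A$ and show that a localization of it is an Enomoto--Kashiwara algebra. Only the diagram involution $\tau$ is used.

\subsection{Conventions}
Let $(\ ,\ )$ be the standard invariant form on $P$, let $\omega_i$ be the fundamental weights, and put $q_i=q^{(\alpha_i,\alpha_i)/2}$. The algebra $\U$ has generators $E_i$, $F_i$ and $K_\lambda$ for $\lambda\in P$. We write $K_i=K_{\alpha_i}$, and use the coproduct
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
The braiding of $\cC$ is
\[
c_{V,W}(v\otimes w)=q^{-(\wt v,\wt w)}\sum_bF_bw\otimes E_bv .
\]
Here $\sum_bF_b\otimes E_b=1-\sum_i(q_i-q_i^{-1})F_i\otimes E_i+\cdots$ is the quasi-R-matrix. The $E_b$ and $F_b$ are homogeneous bases of $\U^+$ and $\U^-$, and $|b|$ denotes the weight of $E_b$.

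For $\lambda\in P^+$, let $V(\lambda)$ be the simple module of highest weight $\lambda$, and $V_\lambda$ the simple module of \emph{lowest} weight $-\lambda$. We write $V^\tau$ for the twist of $V$ by $\tau$. The same symbols denote the corresponding $G$-modules.

\subsection{The algebra $\A$}
\begin{definition}
A \emph{K-matrix} on a vector space $M$ is a family of linear maps $\KK_V\colon M\otimes V\to M\otimes V^\tau$, natural in $V\in\cC$, such that $\KK_\kk=1$ and
\begin{equation}\label{eq:K}
\KK_{W\otimes V}=(\KK_W\otimes1)\,\KK_V^W,\qquad
\KK^W_V:=(1\otimes c_{V^\tau,W})(\KK_V\otimes1)(1\otimes c_{W,V}).
\end{equation}
\end{definition}

We recall the standard facts; see \cite{KS09,DM20}. Spaces with a K-matrix are the modules over an algebra
\[
\A=\bigoplus_{\lambda\in P^+}\A_\lambda,\qquad \A_\lambda=V_\lambda\otimes(V_\lambda^\tau)^* .
\]
The element $\sk_{f,v}=v\otimes f$ acts by $m\mapsto(1\otimes f)\KK_V(m\otimes v)$. We use the dual for which evaluation $V^\tau\otimes(V^\tau)^*\to\kk$ is $\U$-linear, and denote the resulting action of $\U$ on $\A$ by $\act$. The map $a\otimes b\mapsto ba$ is $\U$-linear. In particular, $T$ acts on $\A$ by algebra automorphisms. Modulo $h$, the algebra $\A$ becomes $\C[G\tau]$ with the conjugation action.

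The family $\KK^W$ is a K-matrix on $M\otimes W$. It comes from an algebra homomorphism $\delta\colon\A\to\A\otimes\U$, which is a coaction. If $v$ has weight $\beta$ and $f$ is supported on the weight $\gamma$ of $V^\tau$, then
\begin{equation}\label{eq:coaction}
\delta(\sk_{f,v})=\sum_{a,b}\sk_{fE_a,F_bv}\otimes F_aK_{|a|-\gamma}E_bK_{-\beta}.
\end{equation}
We write $\delta(c)=\sum c_{(0)}\otimes c_{(1)}$. Then \eqref{eq:K} reads
\begin{equation}\label{eq:product}
\sk_{f\otimes f',v\otimes v'}=\sum\sk_{f,c_{(1)}v}\,c_{(0)},\qquad c=\sk_{f',v'} .
\end{equation}

\begin{lemma}\label{lem:commute}
For $c,w\in\A$ we have
\begin{equation}\label{eq:commute}
cw=\sum(c_{(1)}\act w)\,c_{(0)} .
\end{equation}
The subalgebra $\A^\U$ is central. It has a basis $Z_\lambda\in\A_\lambda$, indexed by the $\tau$-fixed $\lambda\in P^+$, such that $Z_\lambda$ reduces modulo $h$ to the character of $V_\lambda$ on $G\tau$. Sending $Z_\lambda$ to this character is an isomorphism $\A^\U\cong\kk[G\tau]^G$.
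\end{lemma}

\begin{proof}
By \eqref{eq:K} and naturality with respect to the braiding,
\[
\KK_V^{W^\tau}(\KK_W\otimes1)=(1\otimes c_{V^\tau,W^\tau})\KK_{V\otimes W}(1\otimes c_{V,W}^{-1})=\KK_{W\otimes V}=(\KK_W\otimes1)\KK_V^W .
\]
Thus $\KK_W$ is $\A$-linear. Composing with evaluation, we find that the action map $M\otimes\A\to M$, $m\otimes w\mapsto wm$, is $\A$-linear. This is \eqref{eq:commute}, and it shows that $\A^\U$ is central.

For a $\tau$-equivariant object $V$ with ribbon twist $\theta_V$, put $\KK'_V=\KK_V(1\otimes\theta_V^{-1})$, and let $Z_V\in\A^\U$ be its partial quantum trace. In \eqref{eq:K} for $\KK'$, the last braiding is replaced by $c_{V,W}^{-1}$. The traced strand can therefore be pulled off, giving $Z_{W\otimes V}=Z_WZ_V$. Moreover, $Z_V$ is additive, and it vanishes when $\tau$ exchanges two complementary summands of $V$. Hence the elements $Z_\lambda=Z_{V_\lambda}$ multiply as the characters on $G\tau$ do.
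\end{proof}

Characters of $\A^\U$ are thus the semisimple classes of $G\tau$; see \cite{Moh03}. We call them \emph{central characters}. A two-sided ideal of $\A$ is \emph{stable} if it is a $\U$-submodule. A stable ideal is \emph{$\U$-prime} if it is prime with respect to products of stable ideals. For an $\A$-module $M$, let $\fI_M$ be the largest stable ideal that kills $M$. It is the sum of all $\U$-submodules of $\Ann M$.

\subsection{Enomoto--Kashiwara algebras}
For any symmetrizable Cartan matrix with an involution $\tau$, the algebra $\EK$ is generated by $e_i$, $f_i$ and commuting invertible elements $t_i=t_{\tau i}$. The relations are the quantum Serre relations among the $e_i$ and among the $f_i$, together with
\begin{equation}\label{eq:EK}
\begin{gathered}
t_if_jt_i^{-1}=q^{(\alpha_i+\alpha_{\tau i},\alpha_j)}f_j,\qquad
t_ie_jt_i^{-1}=q^{-(\alpha_i+\alpha_{\tau i},\alpha_j)}e_j,\\
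e_if_j-q^{(\alpha_i,\alpha_j)}f_je_i=\delta_{ij}+\delta_{\tau i,j}t_i .
\end{gathered}
\end{equation}
This is the algebra of \cite{EK06} with parameter $q^{-1}$, except that we allow fixed vertices.

In finite type, put $a_\lambda=\sk_{f,v}$, where $v\in V_\lambda$ is a lowest weight vector and $f$ is dual to it. We have $\delta(a_\lambda)=a_\lambda\otimes K_{\lambda+\tau\lambda}$ and $\wt a_\lambda=\tau\lambda-\lambda$. By \eqref{eq:commute} and \eqref{eq:product}, the $a_\lambda$ are commuting normal elements, and $a_\lambda a_\mu$ is a power of $q$ times $a_{\lambda+\mu}$. Inverting them, we obtain an algebra $\A[a^{-1}]$ with elements $a_\lambda$ for all $\lambda\in P$, defined up to powers of $q$.

\begin{prop}\label{prop:EK}\leavevmode
\begin{enumerate}
\item The algebra $\EK$ is a right $\U$-comodule algebra via
\begin{equation}\label{eq:EKcoaction}
\begin{gathered}
\delta(f_i)=f_i\otimes K_i^{-1}+1\otimes F_i,\qquad
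\delta(t_i)=t_i\otimes K_i^{-1}K_{\tau i}^{-1},\\
\delta(e_i)=e_i\otimes K_i^{-1}+(q_i^{-1}-q_i^{-3})\otimes E_iK_i^{-1}.
\end{gathered}
\end{equation}
\item In finite type, $\A[a^{-1}]$ is generated by the $a_\lambda$ and by elements $e_i,f_i$ that satisfy \eqref{eq:EK}, \eqref{eq:EKcoaction} and the Serre relations. Here $t_i$ is a nonzero multiple of $a_{-\alpha_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $X_{ij}=e_if_j-q^{(\alpha_i,\alpha_j)}f_je_i-\delta_{ij}$. When we substitute the formulas for $\delta(e_i)$ and $\delta(f_j)$, the mixed terms cancel, and the terms in $1\otimes\U$ contribute $\delta_{ij}\otimes(1-K_i^{-2})$. Hence
\begin{equation}\label{eq:X}
\delta(X_{ij})=X_{ij}\otimes K_i^{-1}K_j^{-1}.
\end{equation}
As for the coproduct of $\U$, a Serre element $X$ of weight $\pm\beta$ satisfies $\delta(X)=X\otimes K_{-\beta}$. This proves (1).

For (2), write $a_\lambda=\sk_{f,v}$. Take $e_i$ proportional to $\sk_{f,E_iv}a_\lambda^{-1}$ with $\lambda=\omega_i$. Take $f_i$ proportional to $\sk_{f',v}a_\lambda^{-1}$ with $\lambda=\omega_{\tau i}$, where $f'$ is the weight vector with $f'E_i=f$. By \eqref{eq:coaction}, the scalars can be chosen so that \eqref{eq:EKcoaction} holds. Each scalar is $h^{-1}$ times a unit of $\C[\![h]\!]$.

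Formula \eqref{eq:coaction} also shows that an element $X$ with $\delta(X)=X\otimes K_\beta$ is a combination of the $a_\eta$ with $\eta+\tau\eta=\beta$. If $X$ is a weight vector, then $\tau\eta-\eta=\wt X$ as well. These two equations have no solution for a Serre element, so the Serre elements vanish. For $X_{ij}$ they force $j=\tau i$ and $\eta=-\alpha_i$.

By \eqref{eq:commute},
\begin{equation}\label{eq:inner}
F_i\act w=f_iw-(K_i^{-1}\act w)f_i,\qquad
(q_i^{-1}-q_i^{-3})E_iK_i^{-1}\act w=e_iw-(K_i^{-1}\act w)e_i .
\end{equation}
Taking $w=f_{\tau i}$ in the second formula, we see that $X_{i,\tau i}$ reduces modulo $h$ to a nonzero multiple of
$(\sk_{f,v}\sk_{f',E_iv}-\sk_{f',v}\sk_{f,E_iv})/\sk_{f,v}^2$, with $\lambda=\omega_i$. This minor is a nonzero function on $G\tau$, so $t_i:=X_{i,\tau i}\ne0$.

Finally, \eqref{eq:inner} shows that the subalgebra generated by $e_i,f_i,a_\lambda$ is $\U$-stable. The element $a_\lambda$ is the tensor product of a lowest and a highest weight vector, so it generates the $\U$-module $\A_\lambda$. Thus this subalgebra is $\A[a^{-1}]$.
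\end{proof}

The elements $t_it_{\tau i}^{-1}$ are central in $\A[a^{-1}]$. If they act on a module by scalars, then after twisting by an element of $T$ they act by $1$, and the module becomes an $\EK$-module.

\section{iQuantum groups as slices}
In this section we show that a finite-dimensional simple $\Ui$-module $M$ is determined up to gauge by $\fI_M$, and we construct modules from stable ideals.

\subsection{The universal K-matrix}
Let $\U_\bullet$ be the Hopf subalgebra generated by the $E_j,F_j$ with $j\in I_\bullet$ and the $K_\eta$ with $\eta\in P^\Theta$. The right coideal subalgebra $\Ui$ is generated by $\U_\bullet$ and
\[
B_i=F_i+\varsigma_iT_{w_\bullet}(E_{\sigma i})K_i^{-1},\qquad i\in I_\circ .
\]
Over $\kk$, the isomorphism class of $\Ui$ is the same for all permitted parameters \cite{Ko14,Wa21}. We take $\varsigma_i\in\pm q^\Z$ as in \cite{BW18,BK19}, so that $\Ui$ specializes to $U(\fk)$.

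We grade modules by \emph{level}, in which $\alpha_i$ counts $1$ for $i\in I_\circ$ and $0$ for $i\in I_\bullet$. Note that $\Theta$ reverses levels. For simple $V$, let $V_{\rm bot}$ and $V^{\rm top}$ be the lowest and highest levels. They are simple $\U_\bullet$-modules. We use the following results.
\begin{itemize}
\item[(K1)] There are natural isomorphisms of $\Ui$-modules $\cK\colon V\to V^\tau$ that form a K-matrix on the space $\kk$. They are regular and invertible at $h=0$. We have $\cK=\cK^0+\cK'$, where $\cK^0$ maps the weight $\beta$ bijectively to the weight $\Theta\beta$, and $\cK'$ maps it to weights greater than $\Theta\beta$ and of strictly higher level \cite{BW18,BK19}.
\item[(K2)] The homomorphism $\phi\colon\A\to\U$ obtained from $\delta$ and the character in (K1), namely
\begin{equation}\label{eq:phi}
\phi(\sk_{f,v})=\sum_{a,b}f(E_a\cK F_bv)\,F_aK_{|a|-\gamma}E_bK_{-\beta},
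\end{equation}
takes values in $\Ui$. For every $\Ui$-module $M$, the resulting maps $\KK_V$ are isomorphisms of $\Ui$-modules \cite[\S3]{Ko20}.
\item[(K3)] Filter $\U$ by giving degree $1$ to the $F_i$ with $i\in I_\circ$ and degree $0$ to the other generators. The degree $0$ part of $\Ui$ is $\U_\bullet$ \cite[\S6]{Ko14}.
\end{itemize}
By (K2), the action map $M\otimes\A\to M$ is $\Ui$-linear. Since $\U_\bullet$ is a Hopf subalgebra, it follows that $\phi$ intertwines $\act$ with the adjoint action of $\U_\bullet$.

\begin{definition}\label{def:gauge}
Two $\Ui$-modules are \emph{gauge equivalent} if, as $\A$-modules, one is isomorphic to the twist of the other by an element of $T$.
\end{definition}

For $\lambda\in P^+$, put $x_\lambda=\sk_{f,v}$, where $v\in V_\lambda$ is a lowest weight vector and $f$ is dual to the extremal vector $\cK^0v$. Then
\begin{equation}\label{eq:x}
\phi(x_\lambda)=K_{\lambda+\Theta\lambda},\qquad \wt x_\lambda=\Theta\lambda-\lambda .
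\end{equation}
Let $P_\circ^+$ be the set of dominant weights orthogonal to $I_\bullet$. For $\mu\in P_\circ^+$, the vector $\cK v=\cK^0v$ has the highest weight $\sigma\mu$, and $x_\mu$ is a lowest weight vector of $\A$.

\begin{lemma}\label{lem:generate}\leavevmode
\begin{enumerate}
\item The algebra $\Ui$ is generated by $\phi(\A)$ and the $K_\eta$ with $\eta\in P^\Theta$.
\item A finite-dimensional simple $\Ui$-module is simple over $\A$, and its $\A$-module structure determines it up to finitely many possibilities.
\item Let $N\neq0$ be a finite-dimensional $\phi(\A)$-module on which all $x_\lambda$ are invertible. Then $\fI_N$ kills some finite-dimensional simple $\Ui$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\U'$ be the subalgebra in question. Let $\lambda$ be regular, let $v\in V_\lambda$ be a lowest weight vector, and let $j\in I_\bullet$. For a suitable $f$ supported on the weight $\alpha_j-\Theta\lambda$, formula \eqref{eq:phi} gives $\phi(\sk_{f,v})=F_jK_{\lambda+\Theta\lambda}$. For $f$ dual to $\cK^0v$, it shows that $\phi(\sk_{f,E_jv})$ is a nonzero multiple of $K_{\Theta\lambda}E_jK_{\lambda-\alpha_j}$. Hence $\U_\bullet\subset\U'$.

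Now take $V=V_\mu$ with $\mu=\sum_{i\in I_\circ}\omega_i$, and let $f$ be dual to the highest weight vector of $V^\tau$. For a vector $v$ of weight $\beta$ one level above the bottom, put $F^{(v)}=\sum_af(E_a\cK^0v)F_a$. This element has degree $1$. Modulo degree $0$, we have
\[
\phi(\sk_{f,v})\equiv\sum_{E_b\in\U_\bullet}F^{(F_bv)}K_{|b|-\Theta\beta}E_bK_{-\beta}.
\]
The factor to the right of $F^{(F_bv)}$ lies in $\U_\bullet$, and it is invertible when $E_b=1$. By induction on $\beta$, every $F^{(v)}$ is congruent to an element of $\U'$. If $\Theta\beta=\sigma\mu-\alpha_i$, then $F^{(v)}$ is a nonzero multiple of $F_i$. By (K3), we conclude that $B_i\in\U'$.

(2) On a finite-dimensional simple module, $K_\eta$ is diagonalizable with eigenvalues in one coset of $q^\Z$. It therefore acts as a polynomial in $K_{2\eta}$, and it is determined by $K_{2\eta}$ up to sign. By \eqref{eq:x}, $K_{2\eta}$ is a ratio of two elements of $\phi(\A)$. Now apply (1).

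(3) Let $\U''$ be the localization of $\phi(\A)$ at the normal elements $\phi(x_\lambda)$. It is a right coideal subalgebra, since $\Delta\phi=(\phi\otimes1)\delta$. Its group-like elements form a monoid lying between $(1+\Theta)P$ and $P^\Theta$, so they form a group. A pointed Hopf algebra is faithfully flat over any right coideal subalgebra whose group-like elements form a group \cite{Ma91}. Hence $\U\otimes_{\U''}N\ne0$, and so $\Ui\otimes_{\U''}N\neq0$. By (1), the latter module is a finite sum of the $T$-twists $K_\eta\otimes N$. It is thus finite-dimensional and killed by $\fI_N$.
\end{proof}

\subsection{Lowest weight vectors}
By a lowest weight vector we mean a weight vector killed by all $F_i$.

\begin{lemma}\label{lem:lowest}\leavevmode
\begin{enumerate}
\item If $c\in\A$ is a lowest weight vector and $\phi(c)=0$, then $c=0$.
\item If a lowest weight vector $c\in\A$ kills a finite-dimensional $\Ui$-module $M$, then $c\in\fI_M$.
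\item Let $a\in\A$ be a weight vector killed by the $F_j$ with $j\in I_\bullet$. Suppose that $\mu\in P_\circ^+$ and that $(\mu,\alpha_i)$ is sufficiently large for all $i\in I_\circ$. Then the stable ideal generated by $a$ contains a lowest weight vector $a'$ with $\wt a'=\wt(x_\mu a)$ and $\phi(a')=\phi(x_\mu a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Regard $c=\sum\sk_{f,v}$ as the functional $Y\mapsto\sum f(Yv)$ on natural linear maps $Y\colon V\to V^\tau$. In \eqref{eq:phi}, the difference $\beta-\gamma=\wt c$ is fixed, so the Cartan factor determines $\beta$. The triangular decomposition of $\U$ then shows that $c$ vanishes on $\U^0\U^+\cK\U^-\U^0$. The condition $F_i\act c=0$ says that $c(F_iY)$ is a nonzero multiple of $c(YF_i)$ for homogeneous $Y$. Hence $c$ vanishes on $\U\cK$. Since $\cK$ is invertible, the density theorem gives $c=0$.

(2) Let $W=\U\act c$. The action map $M\otimes W\to M$ is $\Ui$-linear and kills $M\otimes c$, so it kills $M\otimes W_{\rm bot}$. We show that this subspace generates $M\otimes W$. By \eqref{eq:phi}, the isomorphism $\KK_W$ maps it into $M\otimes(W^\tau)^{\rm top}$, and hence onto it by dimension. Since $\Delta(B_i)-1\otimes F_i\in\Ui\otimes\U^0\U^+$, descending induction on the level shows that $M\otimes(W^\tau)^{\rm top}$ generates $M\otimes W^\tau$.

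(3) Let $v\in V_\mu$ be a lowest weight vector. The space $\mathcal N=v\otimes(V_\mu^\tau)^*$ is a $\U^-\U^0$-submodule of $\A$. The $\U^-$-module $V_\mu^\tau$ has one generator, and its relations are $F_i^{n_i+1}$ with $n_i=\langle\sigma\mu,\alpha_i^\vee\rangle$. Our assumptions say that these elements kill $a$. By duality, $(\U^-\act a)\otimes\mathcal N$ contains a lowest weight vector
\[
a\otimes x_\mu+\sum_ka_k\otimes\sk_{f_k,v},
\]
in which every $f_k$ vanishes on the highest weight line. By \eqref{eq:phi}, $\phi(\sk_{f_k,v})=0$. Take $a'=x_\mu a+\sum_k\sk_{f_k,v}a_k$.
\end{proof}

Let $z_1,\dots,z_r$ be the elements $x_\mu$ for which $\mu$ is the sum of the $\omega_i$ over a $\sigma$-orbit in $I_\circ$. We have $\phi(z_k)=1$, and the weights of the $z_k$ form a basis of
\[
\mathfrak a=\ker(1+\Theta)\subset P\otimes\mathbb R .
\]
Let $S\subset T$ be the common kernel of these weights. Its identity component is the Zariski closure of the elements by which the $K_\eta$, $\eta\in P^\Theta$, act. For an ideal $\fp\subset\A$, let $\fp^{\rm gr}$ be the ideal spanned by the weight vectors in $\fp$.

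\begin{lemma}\label{lem:twist}
Let $\fp$ be $\ker\phi$ or the annihilator in $\A$ of a $\Ui$-module. Then
\[
\fp^{\rm gr}+(z_1-1,\dots,z_r-1)=\bigcap_{t\in S}t(\fp),
\]
and the intersection has finitely many distinct terms. If a finite-dimensional simple $\A$-module is killed by $\fp^{\rm gr}$ and by none of the $z_k$, then one of its $T$-twists is killed by $\fp$.
\end{lemma}

\begin{proof}
The inclusion $\subset$ is clear. Let $a$ be an $S$-eigenvector in the right-hand side. Multiplying its weight components by monomials in the $z_k$ produces a weight vector in $\fp$ that is congruent to $a$ modulo the $z_k-1$. This proves the equality. The identity component of $S$ preserves $\fp$, which gives finiteness.

The $z_k$ are central modulo $\fp^{\rm gr}$, so they act by nonzero scalars on the simple module. After a twist they act by $1$. The annihilator of the module is prime, so it then contains one of the ideals $t(\fp)$.
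\end{proof}

\subsection{Modules and stable ideals}
\begin{definition}
Let $N$ be a direct sum of modules $V_\lambda$, over $\U$ or over $G$. We call $N$ \emph{$\Theta$-bounded} if its multiplicities are bounded and $\lambda+\Theta\lambda$ takes finitely many values on its constituents $V_\lambda$. We call $N$ \emph{$\Theta$-regular} if, for every $n$, it has a constituent $V_\lambda$ with $(\lambda,\alpha_i)>n$ for all $i\in I_\circ$.
\end{definition}

\begin{theorem}\label{thm:slice}
Let $M$ and $M'$ denote finite-dimensional simple $\Ui$-modules.
\begin{enumerate}
\item The ideal $\fI_M$ is $\U$-prime and contains the kernel of a central character. The quotient $\A/\fI_M$ is $\Theta$-bounded and $\Theta$-regular.
\item We have $\fI_M=\fI_{M'}$ if and only if $M$ and $M'$ are gauge equivalent. Gauge classes are finite.
\item Let $\fI$ be a stable ideal such that $\A/\fI$ is $\Theta$-bounded and $x_\mu\notin\fI$ for all $\mu\in P_\circ^+$. Then $\fI\subset\fI_M$ for some $M$.
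\end{enumerate}
\end{theorem}

\begin{proof}
(1) The first assertion holds because $M$ is simple over $\A$. By Lemma \ref{lem:lowest}(2), the lowest weight vectors of weight $-\lambda$ in $\A/\fI_M$ embed in $\End M$. Conjugation by $K_\eta$, for $\eta\in P^\Theta$, acts on them by $q^{-(\eta,\lambda)}$. This gives $\Theta$-boundedness. The elements $x_\mu$ act invertibly on $M$, which gives $\Theta$-regularity.

(2) Twisting by $T$ does not change $\fI_M$. Conversely, the ideal $(\Ann M)^{\rm gr}$ is a $\U_\bullet$-module, so it is determined by its weight vectors that are killed by the $F_j$, $j\in I_\bullet$. By Lemma \ref{lem:lowest}(2) and (3), such a vector $a\in\A$ kills $M$ if and only if $a'\in\fI_M$. Hence $\fI_M$ determines $(\Ann M)^{\rm gr}$, and Lemma \ref{lem:twist} shows that it determines the gauge class.

The $z_k$ act by $1$ on all $\Ui$-modules, so a twist relating two of them lies in $S$. Finiteness follows from Lemmas \ref{lem:twist} and \ref{lem:generate}(2).

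(3) Put $\fJ=(\ker\phi)^{\rm gr}$. By \eqref{eq:x}, the $x_\lambda$ are normal modulo $\fJ$ and satisfy $x_\lambda x_{\lambda'}\equiv x_{\lambda+\lambda'}$. Let $D$ be the localization of $\A/(\fI+\fJ)$ at the $x_\mu$, $\mu\in P_\circ^+$. It is graded by $P$, and $\U_\bullet$ acts on it.

We first show that $D\neq0$. Otherwise some $x_\mu$ lies in $\fI+\fJ$. By complete reducibility, it is congruent modulo $\fJ$ to a weight vector $a\in\fI$ killed by the $F_j$, $j\in I_\bullet$. Lemma \ref{lem:lowest}(3) gives a lowest weight vector $a'\in\fI$ with the same weight and the same image under $\phi$ as some $x_{\mu+\mu'}$. By Lemma \ref{lem:lowest}(1), $x_{\mu+\mu'}=a'\in\fI$, a contradiction.

Next, take finitely many $\U_\bullet$-lowest vectors of $D$ of one weight. By Lemma \ref{lem:lowest}(3), after multiplication by a single $x_\mu$ they come from lowest weight vectors of $\A/\fI$. Thus $\Theta$-boundedness shows that the spaces of $\U_\bullet$-lowest vectors in $D$ have bounded dimension. It also shows that their weights lie in finitely many cosets of the lattice spanned by the $\wt z_k$. Hence $D$ is a finite module over the central subalgebra $\kk[z_1^{\pm1},\dots,z_r^{\pm1}]$.

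We claim that every $x_\lambda$, $\lambda\in P^+$, is nonzero in $D$. The vector $x_\lambda$ generates the $\U_\bullet$-module $(V_\lambda)_{\rm bot}\otimes((V_\lambda^\tau)^{\rm top})^*$. The remaining coefficients $\sk_{f',v'}$ with $v'\in(V_\lambda)_{\rm bot}$ lie in $\fJ$, by \eqref{eq:phi}. So if $x_\lambda=0$ in $D$, then \eqref{eq:product} shows that $\sk_{g,u}=0$ in $D$ for all $u\in V\otimes(V_\lambda)_{\rm bot}$ and all $V$. Choose a simple $V$ whose bottom level is dual to that of $V_\lambda$ for the subdiagram $I_\bullet$. Then $V_{\rm bot}\otimes(V_\lambda)_{\rm bot}$ contains the lowest weight vector of a summand $V_\mu$ with $\mu\in P_\circ^+$. This gives $x_\mu=0$ in $D$, which is impossible.

In particular $x_\rho$ is not nilpotent in $D$, where $\rho=\sum_i\omega_i$. The Jacobson radical of $D$ is nilpotent, so $x_\rho$ is nonzero on some simple $D$-module $N$. This module is finite-dimensional. Being normal, $x_\rho$ is invertible on $N$, and hence so are all $x_\lambda$. By Lemma \ref{lem:twist}, a twist of $N$ is a $\phi(\A)$-module. Lemma \ref{lem:generate}(3) completes the proof.
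\end{proof}

\section{Stable ideals and enveloping algebras}
Throughout this section we fix $s\in\mathcal S$, with centralizer $L\subset G$ and $\fl=\g^s$. The group $L$ is connected by Steinberg's theorem \cite{St68}, and $T^\tau$ is a maximal torus of it. We prove the following.

\begin{theorem}\label{thm:ideals}
There is a bijection $\chi\mapsto\chi'$ from the central characters of $\A$ with monomial part $s$ to the moderate central characters of $U(\fl)$. For each $\chi$, there is a bijection $J\mapsto\fI(s,J)$ from the ideals of $U(\fl)/(\ker\chi')$ to the stable ideals of $\A/(\ker\chi)$. It preserves inclusions and products, and $\A/\fI(s,J)$ has the same multiplicities as the $G$-module $\Ind_L^G(U(\fl)/J)$.
\end{theorem}

We identify these ideals with their preimages in $U(\fl)$ and $\A$.

\subsection{A degeneration adapted to $s$}
Write $s=\nu(h)s_0\tau$, where $s_0\in T^\tau(\C)$ and $\nu$ is a $\tau$-fixed rational coweight. We may assume that $\nu$ is dominant. Then $L$ is the common centralizer of $\nu$ and $s_0\tau$, so it is defined over $\C$. In this subsection the groups are complex.

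Let $\pi=h^{1/n}$, where $n\geq3$ and $n\nu$ is integral, and put $R=\C[\![\pi]\!]$. The standard $R$-forms of the modules $V_\lambda$ give lattices $\A_{\lambda,R}$. Define
\[
\Lambda=\bigoplus_\lambda h^{\langle\nu,\lambda\rangle}\A_{\lambda,R}.
\]
This is an $R$-algebra, since $\A_\lambda\A_\mu\subset\bigoplus_{\gamma\le\lambda+\mu}\A_\gamma$. Its reduction modulo $\pi$ is obtained from $\C[G\tau]$ by deleting from each product the components with $\langle\nu,\lambda+\mu-\gamma\rangle>0$. Thus $X=\operatorname{Spec}\Lambda/\pi\Lambda$ is a fiber of the Vinberg degeneration of $G\tau$. The group $G\times G$ acts on $X$, and conjugation is the diagonal action.

For each $V$, the module $\Hom_\U(V,\Lambda)$ is finitely generated over $\Lambda^\U$. To see this, filter $\Lambda$ by the height of $\lambda$. The associated graded algebra has pieces of finite rank, and modulo $\pi$ it is a finitely generated commutative $G$-algebra. Hilbert's finiteness theorem and Nakayama's lemma then apply.

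Let $\bar s\in X$ be the point that acts on $V_\lambda$ by the limit of $h^{\langle\nu,\lambda\rangle}s$. This operator is $s_0\tau$ composed with the projection to the lowest $\nu$-eigenspace. Let $\g=\fn_\nu^-\oplus\g^\nu\oplus\fn_\nu^+$ be the decomposition defined by $\nu$.

\begin{lemma}\label{lem:geometry}\leavevmode
\begin{enumerate}
\item The orbit $X^0=(G\times G)\bar s$ is open and dense in $X$. The Lie algebra of the stabilizer of $\bar s$ in $G\times G$ is
\[
\mathfrak s=\{(\operatorname{Ad}_{s_0\tau}l+n_-,\ l+n_+)\mid l\in\g^\nu,\ n_\pm\in\fn_\nu^\pm\}.
\]
\item The conjugation orbit $G\bar s$ is closed, its stabilizer is $L$, and $\bar sL$ is a slice to it.
\item The fiber $F$ of $X\to X/\!/G$ through $\bar s$ is isomorphic to $G\times_L\mathcal N_\fl$, where $\mathcal N_\fl$ is the nilpotent cone. It lies in $X^0$.
\item Completion at $\bar s$ is a bijection from the $G$-stable ideals $\mathfrak j\subset\C[F]$ to the $\g$-stable ideals of $\widehat{\mathcal O}_{F,\bar s}$. The $\g$-finite part of the completion of $\C[F]/\mathfrak j$ is $\C[F]/\mathfrak j$.
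\end{enumerate}
\end{lemma}

\begin{proof}
The summands of $\C[X]$ are distinct simple $G\times G$-modules, and none of them vanishes at $\bar s$. Hence $\C[X]$ embeds in $\C[G\times G]$ and the orbit is dense. The stabilizer is read off from the images and kernels of the operators defining $\bar s$. This proves (1).

Intersecting with the diagonal gives the stabilizer $L$. The formula for $\mathfrak s$ shows that $\bar sL$ is transversal to $G\bar s$ and has complementary dimension. The centralizer of $T^\tau\subset L$ in $G$ is $T$. By Luna's criterion \cite{Lu75}, $G\bar s$ is closed if $T\bar s$ is closed. The latter holds because the $a_\lambda$ do not vanish at $\bar s$, and their weights $\tau\lambda-\lambda$ positively span the characters of $T/T^\tau$.

Luna's slice theorem \cite{Lu73} now describes $F$. Every orbit closure in $F$ contains $\bar s$, so $F\subset X^0$. Finally, $\widehat{\mathcal O}_{F,\bar s}$ is coinduced from the $\fl$-algebra $\widehat{\mathcal O}_{\mathcal N_\fl,0}$. The latter is the product of the isotypic components of $\C[\mathcal N_\fl]$, which are finite-dimensional. Since $L$ is connected, (4) follows by Frobenius reciprocity.
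\end{proof}

\subsection{Local structure}
Let $\fM\subset\Lambda$ be the maximal ideal of $\bar s$, which contains $\pi$. Let $\hL$ be the $\fM$-adic completion; we also write $\fM$ for its maximal ideal. It is a flat deformation of $\widehat{\mathcal O}_{X,\bar s}$, and completion is exact; compare \cite[\S2.4]{Lo11}. The operators $E_i$, $F_i$ and $\ft$ act continuously on $\hL$. After rescaling, the $a_\lambda$ lie in $1+\fM$, so they have logarithms. Moreover, $he_i,hf_i\in\hL$.

We have $\delta(c)\equiv c\otimes1$ modulo $h$. By \eqref{eq:commute}, the bracket $\{c,w\}=h^{-1}[c,w]$ is therefore defined on $\hL$. Let $\sum_kc_k\otimes\xi_k\in\C[X]\otimes\g$ be the reduction of $h^{-1}(\delta(c)-c\otimes1)$. Then, modulo $\pi$,
\begin{equation}\label{eq:Poisson}
\{c,w\}=\sum_kc_k\,(\xi_k\act w).
\end{equation}
Put $\kappa(c)=\sum_kc_k(\bar s)\xi_k$. Since $\delta$ is multiplicative, this defines a linear map $\kappa\colon T^*_{\bar s}X\to\g$.

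Let $U_h(\fl)$ be the $R$-subalgebra of $U(\fl)$ generated by $h\fl$, and let $\widehat U_h(\fl)$ be its completion at the ideal generated by $\pi$ and $h\fl$.

\begin{prop}\label{prop:decomposition}
There is a $T^\tau$-equivariant isomorphism
\[
\hL\cong R[\![y_1,\dots,y_m]\!]\hot\widehat{\mathsf W}\hot\widehat U_h(\fl).
\]
Here $\ft^{-\tau}$ acts by the partial derivatives in the $y_k$. The factor $\widehat{\mathsf W}$ is a completed Weyl algebra with generators $p_k,u_k$ satisfying $[p_k,u_l]=h\delta_{kl}$. The weights of the $u_k$ are those of $\fn^-/(\fn^-\cap\fl)$.
\end{prop}

\begin{proof}
Let $e_\alpha,f_\alpha$ be dual root vectors, and identify weights with elements of $\ft$. Expanding \eqref{eq:coaction} to first order gives
\[
\kappa(\sk_{f,v})=-f(\bar sv)(\beta+\gamma)-2\sum_{\alpha>0}\big(f(e_\alpha\bar sv)f_\alpha+f(\bar sf_\alpha v)e_\alpha\big).
\]
The point $\bar s$ has the open neighborhood $N^+T\bar sN^-\cong N^+\times T\times N^-$. So $\kappa$ identifies the cotangent spaces of the factors $N^\pm$ with $\fn^\mp$, and $\kappa(d\log a_\lambda)=\lambda+\tau\lambda$.

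Take the $y_k$ to be the central elements $\log a_\lambda$, where $\lambda$ runs over a basis of $(1-\tau)P$. They are dual to a basis of the commuting derivations $\ft^{-\tau}$. Taylor expansion gives $\hL=R[\![y]\!]\hot\Lambda'$, where $\Lambda'$ is the subalgebra of $\ft^{-\tau}$-invariants. The map $\kappa$ identifies the cotangent space of $\Lambda'/\pi\Lambda'$ with $\fn^-\oplus\ft^\tau\oplus\fn^+$.

By \eqref{eq:Poisson}, the radical of the Poisson form on this space is $\kappa^{-1}(\fl)$. The radical contains the conormal space $N^*$ of $G\bar s$, so it equals $N^*$ by dimension. The symplectic quotient has the weights of $(\fn^-\oplus\ft^\tau\oplus\fn^+)/\fl$, all of which are nonzero.

We now split off the Weyl factor. Choose weight vectors $p,u\in\Lambda'\cap\fM$ with $\{p,u\}\equiv1$ modulo $\fM$. The derivation $\{p,\cdot\}$ induces a partial derivative on the associated graded algebra, which is a polynomial ring. We can therefore correct $u$ successively so that $\{p,u\}=1$. Taylor expansion with respect to $\{p,\cdot\}$ and $\{u,\cdot\}$ writes $\Lambda'$ as the completed tensor product of a Weyl algebra and its centralizer. Repeating, we obtain $\Lambda'=\widehat{\mathsf W}\hot\Lambda''$, where $\Lambda''/\pi\Lambda''$ has cotangent space $N^*$.

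The maximal ideal $\mathfrak m$ of $\Lambda''$ is closed under the bracket, and $\{\mathfrak m^i,\mathfrak m^j\}\subset\mathfrak m^{i+j-1}$. Apply \eqref{eq:Poisson} to functions that vanish on $G\bar s$. It shows that the induced bracket on $N^*$ is $[\varphi,\psi]=\kappa(\varphi)\cdot\psi$. Since $N^*\cong\fl$ as an $L$-module, the Lie algebra $N^*$ is a central extension of $[\fl,\fl]$, with center $\kappa^{-1}(\mathfrak z(\fl))$. Hence each finite-dimensional Lie algebra $\mathfrak m/\mathfrak m^j$, $j\geq 2$, has Levi factor $[\fl,\fl]$. Choosing $T^\tau$-stable Levi subalgebras compatibly, we lift $[\fl,\fl]$ to $\mathfrak m$.

It remains to lift the center. Let $\lambda=\tau\lambda$ be orthogonal to the roots of $\fl$. By \eqref{eq:commute}, $\{\log a_\lambda,\cdot\}$ is the action of $2\lambda\in\ft^\tau$, which is zero on $\Lambda''$. After subtracting a combination of the $u_kp_k$, the element $\log a_\lambda$ becomes central and lies in $\Lambda''$. Altogether we obtain a homomorphism $\widehat U_h(\fl)\to\Lambda''$. Modulo $\pi$, it is a map of power series rings that is bijective on cotangent spaces. Hence it is an isomorphism.
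\end{proof}

We fix one such isomorphism for each $s$, and extend scalars when $n$ is increased.

\subsection{Comparison of ideals}
An ideal is \emph{saturated} if the quotient has no $\pi$-torsion.

\begin{proof}[Proof of Theorem \ref{thm:ideals}]
A closed saturated ideal of $\hL$ is preserved by all brackets. By \eqref{eq:inner}, it is stable as soon as it is $\ft$-stable. Taylor expansion in $y_k,p_k,u_k$ then shows that the closed saturated stable ideals of $\hL$ are precisely the extensions of the closed saturated ideals of $\widehat U_h(\fl)$.

For the same reason, the invariants of $\hL$ form the center of $\widehat U_h(\fl)$. By Luna's theorem, both $(\Lambda^\U)^\wedge\to\hL^\U$ and
\[
(\Lambda^\U)^\wedge\longrightarrow R[\![\ft^\tau]\!]^{W_L},\qquad Z\longmapsto\big(\eta\mapsto Z(s\exp\eta)\big),
\]
are isomorphisms modulo $\pi$. Hence they are isomorphisms. As $n$ varies, the continuous characters of $(\Lambda^\U)^\wedge$ are thus identified both with the central characters of monomial part $s$ and with the moderate central characters of $U(\fl)$. This defines $\chi\mapsto\chi'$.

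Fix $\chi$, and take $n$ so large that $\chi(\Lambda^\U)\subset R$. Let $\fI\subset\Lambda$ be a saturated stable ideal containing $\ker\chi$. By finite generation over $\Lambda^\U$, the quotient $\Lambda/\fI$ is $R$-free with finite multiplicities. Its reduction is $\C[F]/\overline\fI$ for a $G$-stable ideal $\overline\fI$. By exactness, the closure of $\fI$ in $\hL$ is saturated, and it reduces to the completion of $\overline\fI$.

Conversely, let $\mathfrak K\subset\hL$ be a closed saturated stable ideal containing $\ker\chi$. By Lemma \ref{lem:geometry}(4), it reduces to the completion of a $G$-stable ideal $\mathfrak j\subset\C[F]$. Put $\fI=\Lambda\cap\mathfrak K$, so that $\overline\fI\subset\mathfrak j$. The same lemma gives, for every $V$,
\[
\dim\Hom_G(V,\C[F]/\overline\fI)=\rk\Hom_\U(V,\Lambda/\fI)\le\rk\Hom_\U(V,\hL/\mathfrak K)\le\dim\Hom_G(V,\C[F]/\mathfrak j).
\]
Hence $\overline\fI=\mathfrak j$. On either side, nested saturated ideals with the same reduction coincide. Closure and intersection are therefore mutually inverse.

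The same argument applies to $U_h(\fl)\subset\widehat U_h(\fl)$, with $\mathcal N_\fl$ in place of $F$. Inverting $\pi$, we obtain the required bijection over $\C(\!(\pi)\!)$. It preserves inclusions and products, and it is compatible with increasing $n$. It thus extends to $\kk$.

Finally, we compare multiplicities. The reduction of $\Lambda/\fI$ is $\Ind_L^GQ_1$, and the reduction of the corresponding quotient of $U_h(\fl)$ is $Q_2$, where $Q_1$ and $Q_2$ are quotients of $\C[\mathcal N_\fl]$. Compute the associated graded algebra at $\bar s$ by the slice theorem, and again by Proposition \ref{prop:decomposition}. This gives
\[
\Sym(\g/\fl)\otimes\gr Q_1\cong\Sym(\g/\fl)\otimes\gr Q_2
\]
as graded $T^\tau$-modules. Hence $\gr Q_1$ and $\gr Q_2$ have the same character in each degree. So $Q_1\cong Q_2\cong U(\fl)/J$ as $L$-modules.
\end{proof}

\section{Classification of finite-dimensional modules}
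We now decide which ideals $\fI(s,J)$ satisfy the conditions of Theorem \ref{thm:slice}.

\subsection{Admissible classes}
We use the local structure theorem in the following form \cite{BLV86,Ti11}. Let $Y$ be an irreducible affine $G$-variety. Let $\Pi(Y)$ be the monoid of all $\lambda$ such that $V_\lambda$ occurs in $\C[Y]$. Consider the parabolic subgroup containing $B^-$ whose Levi factor has the simple roots orthogonal to $\Pi(Y)$, and let $U_Y$ be its unipotent radical. Then $U_Y$ acts generically freely on $Y$, and a generic $B^-$-orbit has dimension $\dim U_Y+\rk\Pi(Y)$. Recall also that $\C[Y]$ has bounded multiplicities if and only if $B^-$ has a dense orbit, that is, if and only if $Y$ is spherical.

The lowest weight vectors of a finitely generated commutative $G$-algebra span a finitely generated algebra. Such a $G$-algebra is therefore $\Theta$-bounded, or $\Theta$-regular, exactly when its reduced quotient is. Let $\mathfrak u$ be the nilradical of $\operatorname{Lie}\mathsf P$, and let $\mathfrak u^-$ be its opposite.

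\begin{lemma}\label{lem:cell}
Let $Y\subset X^0$ be a conjugation orbit such that $\C[\overline Y]$ is $\Theta$-regular. Then no $x_\mu$ with $\mu\in P_\circ^+$ vanishes identically on $Y$.
\end{lemma}

\begin{proof}
The group $B^-\times B^-$ has finitely many orbits on $X^0$, so one of them contains a dense open subset of $Y$. Let $y$ be a generic point of $Y$, and let $\mathfrak s_y\subset\g\oplus\g$ be its stabilizer. Comparing tangent spaces gives
\[
\g_{\rm diag}\subset(\mathfrak b^-\oplus\mathfrak b^-)+\mathfrak s_y .
\]
Both $\g_{\rm diag}$ and $\mathfrak s_y$ are Lagrangian for the difference of the invariant forms on the two summands. Taking orthogonal complements, we get $(\fn^-\oplus\fn^-)\cap\mathfrak s_y\subset\g_{\rm diag}$. By $\Theta$-regularity and the local structure theorem, $\mathfrak u^-$ has zero stabilizer at $y$ under conjugation. Hence
\[
(\mathfrak u^-\oplus\fn^-)\cap\mathfrak s_y=0 .
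\]
This condition is invariant under $B^-\times B^-$, and so is the condition $x_\mu(y)\ne0$. By the Bruhat decomposition, we may assume that $y=n_1\bar sn_2^{-1}$, where $n_1,n_2$ normalize $T$ and $n_2$ sends the negative roots of $\g^\nu$ to negative roots.

We now use Lemma \ref{lem:geometry}(1). Since $0\oplus\fn_\nu^+\subset\mathfrak s$, we have $n_2^{-1}\fn^-\cap\fn_\nu^+=0$, so $n_2\in T$. Every element of $\fn^-$ is the first component of an element of $\mathfrak s$ whose second component lies in $\fn^-$. Hence $n_1^{-1}\mathfrak u^-\cap\fn^-=0$, that is, $\mathfrak u\subset n_1\fn^-$. So $y$ sends the lowest weight vector of $V_\mu$ to a nonzero vector killed by $\mathfrak u$. As $\mu$ is orthogonal to $I_\bullet$, this is a highest weight vector. Thus $x_\mu(y)\neq0$.
\end{proof}

\begin{lemma}\label{lem:criterion}
A class $C\subset G\tau$ is admissible if and only if $\kk[\overline C]$ is $\Theta$-bounded and $\Theta$-regular. In that case $C$ is spherical.
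\end{lemma}

\begin{proof}
The locus in $G\tau$ where all $x_\mu$, $\mu\in P^+_\circ$, are nonzero is conjugate to $\mathsf Pw_0\mathsf P\tau$. Lemma \ref{lem:cell} with $\nu=0$ holds over $\kk$ as well. Hence $C$ meets this cell if and only if $\kk[\overline C]$ is $\Theta$-regular.

Suppose that this is the case. Then $\Pi(\overline C)$ contains all weights $\mu+\sigma\mu$ with $\mu\in P_\circ^+$, and these span $\mathfrak a$. Therefore
\[
\dim C\ \ge\ \dim U_{\overline C}+\rk\Pi(\overline C)\ \ge\ \dim\mathfrak u+\dim\mathfrak a=\dim\g/\fk,
\]
where the last equality is the Iwasawa decomposition. Equality holds throughout if and only if $C$ is spherical and $\Pi(\overline C)\subset\mathfrak a$. Since $\Pi(\overline C)$ is a monoid, this is equivalent to $\Theta$-boundedness.
\end{proof}

\subsection{The classification theorem}
\begin{theorem}\label{thm:classification}
The rule $\fI_M=\fI(s,J)$ defines a bijection between the gauge classes of finite-dimensional simple $\Ui$-modules $M$ and the pairs $(s,J)$ such that $s\in\mathcal S$, $J\subset U(\g^s)$ is primitive with moderate central character, and $C(s,J)$ is admissible.
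\end{theorem}

\begin{proof}
Prime ideals of $U(\g^s)$ with a central character are primitive. By Theorem \ref{thm:ideals}, the $\U$-prime ideals of $\A$ with a central character are thus exactly the ideals $\fI(s,J)$ with $J$ primitive, and they are pairwise distinct.

The quotient $\A/\fI(s,J)$ has the multiplicities of the commutative algebra $\Ind_L^G\gr(U(\fl)/J)$. The reduced spectrum of this algebra is the closure of $C(s,J)$. By Lemma \ref{lem:criterion}, $\A/\fI(s,J)$ is $\Theta$-bounded and $\Theta$-regular if and only if $C(s,J)$ is admissible. Theorem \ref{thm:slice}(1) and (2) now show that our map is well defined and injective.

Conversely, suppose that $C(s,J)$ is admissible, and put $\fI=\fI(s,J)$. The reduction $\C[F]/\overline\fI$ is $\Theta$-regular. Since $F$ has finitely many orbits, the support of this reduction contains an orbit $Y$ such that $\C[\overline Y]$ is $\Theta$-regular. By Lemma \ref{lem:cell}, no $x_\mu$ with $\mu\in P^+_\circ$ lies in $\fI$. Theorem \ref{thm:slice}(3) gives a module $M$ with $\fI\subset\fI_M$.

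Write $\fI_M=\fI(s,J')$, so that $J\subset J'$. Both $C(s,J)$ and $C(s,J')$ are admissible, so $J$ and $J'$ have associated varieties of the same dimension. A proper inclusion of primitive ideals lowers this dimension \cite{BoK76}. Hence $J=J'$.
\end{proof}

\subsection{Split types}
Assume in this subsection that $I_\bullet=\varnothing$ and $\sigma=1$. Then $S=\{t\in T\mid t^2=1\}$. This group acts on $\Ui$ by $B_i\mapsto\alpha_i(t)B_i$. It commutes with $\cK$, by uniqueness of the quasi-K-matrix. So the gauge classes are the $S$-orbits.

Let $\mult(J)$ be the multiplicity of $\gr(U(\g^s)/J)$ along its open orbit. If $J$ is the annihilator of a finite-dimensional simple module $E$, then $\mult(J)=(\dim E)^2$. Let $\mathcal X(C)$ be the lattice generated by $\Pi(\overline C)$. For admissible $C$, it lies between $2P$ and $P$.

\begin{prop}\label{prop:dimension}
In split type, suppose that the gauge class with parameter $(s,J)$ consists of $N$ modules of dimension $d$. Then
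\[
N\,d^2=[\mathcal X(C(s,J)):2P]\cdot\mult(J).
\]
\end{prop}

\begin{proof}
Let $M$ belong to the class, and let $D$ be the localization of $\A/(\Ann M)^{\rm gr}$ at the $z_k$. By Lemma \ref{lem:twist}, $D/(z_k-1)$ is a product of $N$ matrix algebras of size $d$. By Lemma \ref{lem:lowest}(2) and (3), the weight space $D_{-\gamma}$ has dimension $[\A/\fI_M:V_{\gamma+2\mu}]$ for all sufficiently regular $\mu$. Thus $Nd^2$ is the sum of these multiplicities over $\gamma\in P/2P$.

By Theorem \ref{thm:ideals}, we may compute them in $\Ind_L^G\gr(U(\fl)/J)$. Filter this algebra by the powers of its nilradical. The lowest weight vectors of each layer span a finite graded module over $\kk[\Pi(\overline C)]$, where $C=C(s,J)$. The generic ranks of these modules add up to $\mult(J)$. In sufficiently regular weights, each module agrees with its localization, which is graded free over $\kk[\mathcal X(C)]$. Each free summand contributes $[\mathcal X(C):2P]$ to the sum.
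\end{proof}

In split type, a class is admissible exactly when it is spherical of dimension $\dim B^-$.

\begin{example}[Type $\mathrm{AI}_{2n}$]
The largest centralizers in $SL_{2n+1}\tau$ are $SO_{2n+1}$ and $Sp_{2n}$. They have the same dimension, and they give the two admissible classes. Both classes are semisimple, so $J$ is the annihilator of a finite-dimensional simple module $E$. Proposition \ref{prop:dimension} gives $Nd^2=(\dim E)^2$ for the first class, and $Nd^2=2^{2n}(\dim E)^2$ for the second. This agrees with the classical and nonclassical families of \cite{IK05}.
\end{example}

\begin{example}[Split $G_2$ and $E_8$]
In type $E_8$, the centralizer of an element of an admissible class has dimension $120$. Only $\g^s=E_8$, $E_7A_1$, $E_7T_1$ and $D_8$ are large enough. The middle two have no nilpotent orbit of the required dimension, which is $16$ and $14$ respectively. There remain the involution with centralizer $D_8$ and the unipotent class $4A_1$, both of which are spherical. In type $G_2$, the same count leaves the involution with centralizer $A_1\widetilde A_1$ and the unipotent class of dimension $8$. So in both types there are exactly two families of finite-dimensional simple modules.
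\end{example}

\section{Highest weight modules and oKLRW algebras}
We return to an arbitrary Satake diagram and relate $\Ui$ to $\EK$. We then apply this to the oKLRW algebras.

\subsection{Highest weights}
Let $L_\fl(\xi)$ be a simple highest weight $\fl$-module with moderate central character. Let $L_\fl(\xi)_R$ be the $U_h(\fl)$-submodule generated by the highest weight vector. Using Proposition \ref{prop:decomposition}, form
\[
R[u_1,u_2,\dots]\otimes_RL_\fl(\xi)_R,
\]
where $y_k$ acts by $0$ and $p_k$ acts by $h\,\partial/\partial u_k$. Its $T^\tau$-weight spaces have finite rank. The generators of nonnegative weight act by multiples of $\pi$, so every weight vector of $\hL$ acts by a convergent series. Extending scalars to $\kk$, we obtain an $\A[a^{-1}]$-module $\LL(s,\xi)$. We normalize characters so that the highest weight is $0$.

\begin{theorem}\label{thm:highest}
After a $T$-twist, $\LL(s,\xi)$ is a simple highest weight $\EK$-module, and
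\[
\ch\LL(s,\xi)=\ch L_\fl(\xi)\cdot\ch\Sym\big(\fn^-/(\fn^-\cap\fl)\big),\qquad
\fI_{\LL(s,\xi)}=\fI(s,\Ann L_\fl(\xi)).
\]
For every finite-dimensional simple $\Ui$-module $M$, there is such a module with $\fI_{\LL(s,\xi)}=\fI_M$. The eigenvalues of the $a_\lambda$ on its highest weight vector determine the gauge class of $M$.
\end{theorem}

\begin{proof}
The character formula is clear from the construction. The $t_i$ separate the weight spaces, and the $a_\lambda$ act on them by scalars. By Proposition \ref{prop:EK}(2), an $\EK$-submodule is therefore a graded $\A$-submodule. Its weight spaces are finite-dimensional, so by continuity it is preserved by $p_k$, $u_k$ and $\fl$. This proves simplicity.

The ideal $\fI(s,J)$ kills $\LL(s,\xi)$ if and only if $J$ kills $L_\fl(\xi)$, which gives the second formula. By Duflo's theorem, every primitive ideal $J$ is the annihilator of some $L_\fl(\xi)$. The remaining assertions follow from Theorem \ref{thm:classification}, since a simple highest weight module is determined by its highest weight.
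\end{proof}

\subsection{Restrictions of quantum group modules}
Let $\cC^\imath$ be the category of direct summands of restrictions to $\Ui$ of objects of $\cC$.

\begin{theorem}\label{thm:functor}
There is a fully faithful functor $\Phi$ from $\cC^\imath$ to $\EK$-modules, with isomorphisms $\Phi(M\otimes V)\cong\Phi(M)\otimes V$ making it a functor of $\cC$-module categories. It sends simple modules to simple highest weight modules. The image $\LL_0$ of the trivial module is a twist of some $\LL(s,\xi)$ with $\g^s$ conjugate to $\fk$ and $\dim L_\fl(\xi)=1$.
\end{theorem}

\begin{proof}
Let $\fI_0=\fI(s,J)$ be the stable ideal of the trivial $\Ui$-module. By (K1), $\cK$ reduces modulo $h$ to a point $y\in G\tau$ that commutes with $\fk$ and at which no $x_\mu$ vanishes. The inequality in the proof of Lemma \ref{lem:criterion} gives $\g^y=\fk$. Since $\fk$ is reductive, $y$ is semisimple. Hence $y$ is conjugate to $s$, and $J$ has finite codimension.

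For any $\A$-module $N$ with $\fI_N=\fI_0$, the action map gives injections
\begin{equation}\label{eq:hom}
\Hom_\U\big(V,(\A/\fI_0)\otimes V'\big)\hookrightarrow\Hom_\A(N\otimes V,N\otimes V').
\end{equation}
They respect composition, defined on the left by the product of $\A/\fI_0$, and they respect tensoring with $\cC$. For the trivial $\Ui$-module, their images lie in $\Hom_{\Ui}(V,V')$. By specialization, this space has dimension at most $\dim\Hom_\fk(V,V')$. On the other hand, Theorem \ref{thm:ideals} shows that the left side has dimension $\dim\Hom_L(V,(U(\fl)/J)\otimes V')$. Hence $J$ has codimension one, and the left side is $\Hom_{\Ui}(V,V')$.

Let $\LL_0=\LL(s,\xi)$, where $L_\fl(\xi)=U(\fl)/J$. It remains to bound the right side of \eqref{eq:hom} for $N=\LL_0$. Put $Q=R[u]\otimes V_R\subset\LL_0\otimes V$. A weight vector $c\in\fM$ acts on $Q$ as
\[
c\otimes1+h\,(1\otimes\kappa(c))\pmod{h\fM Q}.
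\]
In particular, the $p_k$ act by multiples of $h$. Hence $Q=R[u]\otimes Q_0$, where $Q_0$ is their common kernel, and
\[
Q_0/\pi Q_0=Q/\fM Q=V_R/\pi V_R .
\]
The Lie algebra $\fl$ acts on $Q_0\otimes\kk$. By the displayed formula, after we subtract the character $\xi$, it preserves $Q_0$ and acts on $Q_0/\pi Q_0$ through $\kappa$. A homomorphism is determined by its restriction to $Q_0$, which commutes with $\fl$. Therefore
\[
\dim\Hom_\A(\LL_0\otimes V,\LL_0\otimes V')\le\dim\Hom_\fl(V,V'),
\]
and \eqref{eq:hom} is bijective. This remains true after twisting $\LL_0$ so that $t_i=t_{\tau i}$. As in Theorem \ref{thm:highest}, homomorphisms over $\A$ and over $\EK$ agree. Passing to direct summands defines $\Phi$.

Finally, the center of $\fl$ acts on $Q_0\otimes\kk$ through the weight grading, so this $\fl$-module is semisimple. Hence $\LL_0\otimes V$ is a direct sum of simple highest weight modules, and $\Phi$ preserves simplicity.
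\end{proof}

\subsection{Categorification of tensor products}
In this subsection $I$ is the vertex set of a simply laced quiver with an involution $\tau$ that fixes no vertex, as in \cite{SSX26}. It need not be of finite type. Put $\mathsf v=q^{-1}$, and write $\lambda_i=(\lambda,\alpha_i)$.

For dominant $\mu$, the simple $\EK$-module ${}^\tau V(\mu)$ is generated by a vector $m_\varnothing$ with
\[
e_im_\varnothing=0,\qquad t_im_\varnothing=\mathsf v^{\mu_i+\mu_{\tau i}}m_\varnothing .
\]
It has a nondegenerate symmetric form for which $e_i$ and $f_i$ are adjoint and $(m_\varnothing,m_\varnothing)=1$ \cite{EK06}. Using Proposition \ref{prop:EK}(1), define over $\Q(\mathsf v)$ the $\EK$-module
\[
\mathbb V={}^\tau V(\mu)\otimes V(\lambda^{(1)})\otimes\cdots\otimes V(\lambda^{(\ell)}).
\]

Let $\cR$ be the oKLRW algebra with framing $\mu$ and red strands $\lambda^{(1)},\dots,\lambda^{(\ell)}$ \cite[\S2.4]{SSX26}. Its idempotents $1_x$ are indexed by the words $x$ in black letters $i\in I$ and in these red letters, the latter occurring in the given order. A black strand changes its label from $i$ to $\tau i$ when it meets the mirror on the left. The relations are homogeneous for the following degrees: $2$ for a dot, $-(\alpha_i,\alpha_j)$ for a black crossing, $\lambda_i$ for a red--black crossing, and $\mu_i+\mu_{\tau i}$ for a reflection. By \cite[\S2.6]{SSX26}, $1_x\cR1_y$ is free over the polynomial ring in the dots. A basis is given by one reduced diagram for each signed permutation compatible with the labels.

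Define $m_x\in\mathbb V$ by starting from $m_\varnothing$ and reading $x$ from left to right. Apply $f_i$ for a black letter $i$, and tensor with a highest weight vector $v_\lambda$ for a red letter $\lambda$.

\begin{theorem}\label{thm:categorification}
Let $K_0(\cR)$ be the Grothendieck group of finitely generated graded projective $\cR$-modules. There is an isomorphism
\[
\Q(\mathsf v)\otimes_{\Z[\mathsf v^{\pm1}]}K_0(\cR)\cong\mathbb V,\qquad[\cR1_x]\longmapsto m_x .
\]
Adding a black strand $i$ on the right corresponds to $f_i$, and adding a red strand $\lambda$ on the right corresponds to tensoring with $v_\lambda$.
\end{theorem}

\begin{proof}
We follow the strategy used by Webster for KLRW algebras \cite{We17}. Give $V(\lambda)$ the form for which $F_i$ is adjoint to $(q^{-1}-q^{-3})E_iK_i^{-1}$ and $(v_\lambda,v_\lambda)=1$. By \eqref{eq:EKcoaction}, the product form on $\mathbb V$ makes $e_i$ and $f_i$ adjoint. It is nondegenerate, and the vectors $m_x$ span $\mathbb V$.

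We claim that, for words with $n$ black letters,
\begin{equation}\label{eq:form}
\dim_{\mathsf v}1_x\cR1_y=(1-\mathsf v^2)^{-n}(m_x,m_y).
\end{equation}
If both words end in the last red letter, we may delete it on both sides. Otherwise we may assume that $x=x'i$, so that $(m_x,m_y)=(m_{x'},e_im_y)$. We have
\[
e_if_jm=\mathsf v^{-(\alpha_i,\alpha_j)}f_je_im+\delta_{ij}m+\delta_{\tau i,j}t_im,\qquad
e_i(m\otimes v_\lambda)=\mathsf v^{\lambda_i}e_im\otimes v_\lambda .
\]
So $e_im_y$ is a sum over the letters $i$ and $\tau i$ of $y$, each term deleting that letter. For a letter $i$, the exponent of $\mathsf v$ is the degree of the strand that runs directly to the right end. For a letter $\tau i$ there is also the eigenvalue of $t_i$. Its exponent is the degree of the trip to the mirror and back, during which the strand crosses everything on its left once with each of the labels $\tau i$ and $i$. The reduced diagrams satisfy the same recursion when they are sorted by the origin of the rightmost top strand. This proves \eqref{eq:form}.

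Both sides of the theorem are graded by the number of black letters in each $\tau$-orbit. We show, by induction on $\ell$, that in each degree the number of graded simple $\cR$-modules up to shift is at most the dimension of $\mathbb V$. For $\ell=0$, equality holds by the theorem of Varagnolo--Vasserot \cite{VV11}, which states that the orientifold KLR algebras categorify ${}^\tau V(\mu)$.

For $\ell>0$, let $\cR'$ be the algebra without the last red strand. Let $1_r$ be the sum of the idempotents with exactly $r$ black strands to the right of that strand. For a simple module $N$, take $r$ minimal with $1_rN\ne0$. Then $N$ is determined by the simple module $1_rN$ over
\[
\overline\cR_r=1_r\Big(\cR\Big/\sum_{r'<r}\cR1_{r'}\cR\Big)1_r .
\]
By the basis theorem, $1_r\cR1_r$ is spanned, over the KLR algebra of the last $r$ strands, by reduced diagrams of signed permutations that are increasing on these strands. If one of these strands crosses the last red strand, then the leftmost of them does. We can choose the reduced diagram to begin with that crossing, and it then vanishes in $\overline\cR_r$. The red--black double crossing gives the cyclotomic relation for $\lambda^{(\ell)}$.

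Hence $\overline\cR_r$ is a quotient of the tensor product of $\cR'$ with a cyclotomic KLR algebra. The simple modules of the latter are counted by the weight multiplicities of $V(\lambda^{(\ell)})$ \cite{KK12,We17}. This proves the bound.

By \eqref{eq:form}, in each degree the Gram matrix of the classes $[\cR1_x]$ has rank $\dim\mathbb V$. Together with the bound, this shows that these classes span $\Q(\mathsf v)\otimes K_0(\cR)$ and that the form on it is nondegenerate. The linear relations among the $[\cR1_x]$ and those among the $m_x$ are then both the kernel of the Gram matrix.
\end{proof}

\begin{corollary}\label{cor:AI}
Let the quiver be of type $A_{2n}$, with $\tau$ the nontrivial involution. Let $\Ui$ be the split iquantum group of $(\mathfrak{sl}_{2n+1},\mathfrak{so}_{2n+1})$. Then ${}^\tau V(\mu)=\Phi(M_\mu)$ for a simple summand $M_\mu$ of the restriction of $V(\mu)$, and $\cR$ categorifies
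\[
\Phi\big(M_\mu\otimes V(\lambda^{(1)})\otimes\cdots\otimes V(\lambda^{(\ell)})\big).
\]
\end{corollary}

\begin{proof}
The restriction of $-\alpha_i$ to $T^\tau$ has multiplicity two in $\fn^-$ and multiplicity one in $\mathfrak{so}_{2n+1}$. By Theorem \ref{thm:highest}, the corresponding weight space of $\LL_0$ is a line. So $f_i$ and $f_{\tau i}$ are proportional on the highest weight vector, and \eqref{eq:EK} forces $t_it_{\tau i}=1$ on it. After a $T$-twist we have $t_i=1$ on this vector for all $i$, that is, $\LL_0={}^\tau V(0)$.

By \eqref{eq:EKcoaction}, the vector $m_\varnothing\otimes v_\mu$ of the semisimple module $\Phi(V(\mu))=\LL_0\otimes V(\mu)$ generates a copy of ${}^\tau V(\mu)$. The corollary now follows from Theorems \ref{thm:functor} and \ref{thm:categorification}.
\end{proof}

\end{document}
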